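\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}
\newcommand{\Ators}{A_{\mathrm{tors}}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\hh}{\hat h}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[An optimal degree bound in the Mordell--Lang problem]{An optimal degree bound in the Mordell--Lang problem for abelian varieties}
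\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Galateau and Mart\'inez proved that a subvariety defined in degree $\delta$ in a fixed abelian variety of dimension $g$ has $O(\delta^g)$ maximal torsion cosets. We show that this optimal estimate persists when any finitely generated group is added to the torsion. For all groups of finite rank, we also bound the degree of the cosets in each dimension with the optimal power of $\delta$, up to a polynomial in $\log\delta$ and the Faltings height. This second bound involves neither Serre's constant nor a field of definition. The main tool is a form of Vojta's method for finite sets of points.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety of dimension $g$ over $\Qb$, with a symmetric very ample line bundle $L$. Let $\Gamma\subset A(\Qb)$ be a group of finite rank $r$ containing $\Ators$. For a closed subset $V\subset A$, write $V_\Gamma$ for the Zariski closure of $V\cap\Gamma$. The Mordell--Lang conjecture, now a theorem, describes this set.

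\begin{theorem}[Raynaud, Hindry, Vojta, Faltings, \cite{Ra,Hi,Vo,Fa}]
The irreducible components of $V_\Gamma$ are cosets, that is, translates of abelian subvarieties.
\end{theorem}

\noindent
We are concerned with the number $T(V,\Gamma)$ of these components, and with the degree of the union $V_\Gamma^j$ of those of dimension $j$. We measure $V$ by the least integer $\delta(V)\geq1$ such that $V$ is the zero locus of sections of $L^{\otimes\delta(V)}$. This is at most the invariant with the same name in \cite{GM}.

\subsection{The torsion case}
In rank zero, the right dependence on $V$ is known.

\begin{theorem}[Galateau--Mart\'inez, \cite{GM}]\label{GM}
If $\Gamma=\Ators$, then for every $j$,
\[\deg(V_\Gamma^j)\ll_{A,L}\delta(V)^{g-j}.\]
\end{theorem}

\noindent
The implied constant is exponential in the constant of Serre's theorem on homotheties. The latter is made explicit in \cite{GM2} for powers of elliptic curves and for abelian varieties with complex multiplication.

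\subsection{Groups of positive rank}
Here the exponents are much larger.

\begin{theorem}[R\'emond, \cite{Re}]
There is a constant $c(A,L)$ such that
\[T(V,\Gamma)\leq\big(c(A,L)\deg V\big)^{(r+1)g^{5(\dim V+1)^2}}.\]
\end{theorem}

\noindent
Gao, Ge and K\"uhne \cite{GGK} obtained a bound $c(g,\deg V)^{r+1}$, which is uniform in $A$ but has an unspecified dependence on the degree. Han, Luo and Yu \cite{HLY} extended it to semi-abelian varieties. For curves in their Jacobians, Yu, Yuan and Zhou gave explicit uniform bounds (see \cite{Yu2}).

\subsection{New bounds}
Our main theorem extends Theorem \ref{GM} to positive rank with no loss in $\delta(V)$. Let $A_1\subset A$ be the sum of the simple abelian subvarieties that have multiplicity one in the isogeny decomposition of $A$.

\begin{theorem}\label{main}
Assume that $\Gamma/\Ators$ is finitely generated.
\begin{enumerate}
\item[(i)] For every $V\subset A$, we have $T(V,\Gamma)\ll_{A,L,\Gamma}\delta(V)^g$.
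\item[(ii)] If $\Gamma\subset\Ators+A_1$, then $\deg(V_\Gamma^j)\ll_{A,L,\Gamma}\delta(V)^{g-j}$ for every $V$ and every $j$.
\end{enumerate}
\end{theorem}

\noindent
The condition in (ii) holds for all $A$ if $\Gamma=\Ators$, and for all $\Gamma$ if $A$ has no repeated simple factor. If $A$ is defined over a number field $K$, then (i) shows that $V\cap A(K)$ is covered by $O(\delta(V)^g)$ cosets contained in $V$.

\begin{corollary}\label{curves}
Assume that $\Gamma/\Ators$ is finitely generated, and let $Y\subset A$ be an irreducible curve which is not a coset. Then $|Y\cap\Gamma|\ll_{A,L,\Gamma}\deg(Y)^2$. If $A$ is simple, the exponent $2$ can be replaced by $g/(g-1)$.
\end{corollary}

The second theorem has no restriction on $A$, $\Gamma$ or $j$. Its dependence on $A$ is polynomial in the stable Faltings height $h_F(A)$, so that it adds to Theorem \ref{GM} even when $r=0$.

\begin{theorem}\label{effective}
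There is a constant $C$, depending only on $g$, such that for all $A$, $L$, $\Gamma$, $V$ and $j$,
\[\deg(V_\Gamma^j)\leq C^{r+1}\Big(\max\{1,h_F(A)\}+\log\big(\delta(V)\deg A\big)\Big)^{C}\deg(A)\,\delta(V)^{g-j}.\]
\end{theorem}

\noindent
{\it Remark.} One would like the bound $C^{r+1}\deg(A)\,\delta(V)^{g-j}$ in all cases. We do not prove this. The Faltings height remains in Theorem \ref{effective}, and we remove the logarithm only in the cases of Theorem \ref{main}.

\medskip

The framework of the proof is that of Vojta and Faltings \cite{Vo,Fa}. The new point is to run it on products of finite sets instead of single points. We find that the number of dyadic ranges of large height which carry a proportion $1/\Theta$ of the expected number of points is $O(\log\Theta)$, whatever the degree. Summing over dyadic $\Theta$ then costs only a constant.

Several other ideas are borrowed. Heights of translates replace Mumford's inequality, as in Yuan's approach and in \cite{HLY}. Our lower bound for these heights tests the Hodge index theorem against tangent projectors, a device that Wilms \cite{Wi} uses for curves in their Jacobians. The final induction is due to Amoroso and Viada \cite{AV}. Theorem \ref{main} uses the obstructing hypersurface of \cite{GM} for torsion points, while Theorem \ref{effective} does not.

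Section 2 contains the geometric tools. Section 3 deals with heights, derivatives and small points, and Section 4 with large points. The theorems are proved in Section 5, which ends with their optimality.

\subsection*{Conventions}
Varieties are defined over $\Qb\subset\mathbb C$, and the letters $Y,W,Z$ denote irreducible ones. We write $V^\circ$ for $V$ minus the cosets of positive dimension that it contains. Line bundles are written additively. A {\it polarization} is a symmetric very ample line bundle. The letter $L$ always denotes one, and it is allowed to vary. Degrees and heights refer to $L$ unless a subscript says otherwise. Real N\'eron--Severi classes are viewed as hermitian forms on $\Lie A$, and $M\leq N$ means that $N-M$ is nef. We put
\[\Lambda=\Lambda(A,L):=\max\{1,h_F(A)\}+\log\deg A\geq2.\]
The letter $C$ and the symbols $\ll$, $\gg$ stand for constants depending only on $g$. They may change at each occurrence, and are chosen to be valid in smaller dimension too.

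\section{Geometric preliminaries}

We need interpolation estimates that are uniform in the polarization, and a way to adapt the polarization to a given subvariety.

\subsection{Hilbert functions and free sets}
We say that $Y$ is {\it cut out by $L$} if it is an irreducible component of the zero locus of a family of sections of $L$. Then $\deg Y\leq\deg A$. A line bundle algebraically equivalent to $L$ is a translate of $L$, hence very ample. It follows that the translates of $Y$ are cut out by $2L$.

For $\Sigma\subset A$, let $H(\Sigma;n)$ be the codimension in $H^0(A,nL)$ of the sections vanishing on $\Sigma$. A finite set $S$ is {\it $n$-free} if $H(S;n)=|S|$. Thus $H(\Sigma;n)$ is the largest cardinality of an $n$-free subset of $\Sigma$. The classical bound for the linear span of a projective variety gives, for $n$-free $S$,
\begin{equation}\label{upper}
|S\cap W|\leq H(W;n)\ll n^{\dim W}\deg W.
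\end{equation}
An $n$-free set imposes independent conditions on $(n+1)L+P$ for all $P\in\mathrm{Pic}^0(A)$, so its translates are $(n+1)$-free. If $\psi:A'\to A$ is an isogeny, then $\psi_*\mathcal O_{A'}$ is a sum of such bundles $P$. Hence $\psi^*L$ is a polarization, for which $\psi^{-1}S$ is $(n+1)$-free.

The next lemma is an analogue of the theorem of Chardin and Philippon \cite{CP}. We refer to \cite[Chapter 9]{Laz} for multiplier ideals and vanishing theorems.

\begin{lemma}\label{hilbert}
There is $n_0\ll1$ such that, if $Y$ has dimension $k$ and is cut out by $L$:
\begin{enumerate}
\item[(i)] sections of $n_0L$ generate the ideal of $Y$ at its generic point;
\item[(ii)] $H(Y;n)\gg n^k\deg Y$ for $n\geq n_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $e:=g-k>0$. Let $\mathfrak a$ be the ideal generated by the given sections, and $t\leq e$ its log canonical threshold at the generic point of $Y$. At that point, the multiplier ideal $\mathcal J(\mathfrak a^t)$ is the ideal of $Y$. Its twist by $(2g+1)L$ is globally generated, by Nadel vanishing and Mumford regularity. This proves (i).

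For (ii), we may now suppose that $\mathfrak a$ is generically the ideal of $Y$. Take a log resolution $\pi:X\to A$ of $\mathfrak a$ which is the blow-up of $Y$ near its generic point. Let $E$ be the divisor of this blow-up, and write $\mathfrak a\mathcal O_X=\mathcal O_X(-F)$. For $n>e$, the divisor $N_n=n\pi^*L-eF$ is nef and big, both on $X$ and on $E$. By Kawamata--Viehweg vanishing, the map
\[H^0(X,K_X+E+N_n)\longrightarrow H^0(E,K_E+N_n)\]
is onto, and the dimension $p(n)$ of its target is polynomial in $n>e$. The source is contained in $H^0(A,nL)$. The divisor $K_X+E-eF$ is zero above the generic point of $Y$. Therefore $H(Y;n)\geq p(n)$, and $p$ is the Hilbert polynomial of a sheaf of rank one on $Y$. Its $k$-th difference is $\deg Y$, so $p(n)\geq2^{-k}\deg Y$ for some $e<n\leq g+1$. Applying this to the multiples of $L$ gives (ii).
\end{proof}

\begin{lemma}\label{criterion}
Let $\beta\geq1$. If $\deg Y\leq\beta\deg W$ for every $W\supset Y$, then $Y$ is cut out by $aL$ for some $a\ll\beta$. In particular, if $\Theta\geq2$ and $Y$ contains a $\Theta$-free set of at least $\deg(Y)/\Theta$ points, we can take $a\leq\Theta^C$.
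\end{lemma}
\begin{proof}
Let $X_a$ be the zero locus of the sections of $aL$ that vanish on $Y$. Let $W\supsetneq Y$ be a component of $X_a$. For $n\geq C\max\{a,\beta\}$, Lemma \ref{hilbert} and \eqref{upper} give $H(W;n)>H(Y;n)$, so $W\not\subset X_n$. After at most $g$ such steps, $Y$ is a component. The last assertion follows from \eqref{upper}.
\end{proof}

\begin{lemma}\label{descent}
Let $Y$ be cut out by $L$, of dimension $k\geq1$, and let $\Sigma\subset Y$. Let $\psi:A'\to A$ be an isogeny and $Y'$ a component of $\psi^{-1}Y$. Assume that $Y'\cap\psi^{-1}\Sigma$ lies on an effective $(k-1)$-cycle of $\psi^*L$-degree at most $\beta\deg_{\psi^*L}Y'$, where $\beta\geq1$. Then
\[H(\Sigma;n)\ll\beta n^{k-1}\deg Y\quad\text{for all }n\geq1.\]
In particular, for some $n\ll\beta$, a section of $nL$ vanishes on $\Sigma$ but not on $Y$.
\end{lemma}
\begin{proof}
The degree $d$ of $Y'\to Y$ is the order of the stabilizer of $Y'$ in $\ker\psi$, so every fibre has at least $d$ points. For $n$-free $S\subset\Sigma$, inequality \eqref{upper} on $A'$ gives $d|S|\ll n^{k-1}\beta d\deg Y$. We conclude by Lemma \ref{hilbert}.
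\end{proof}

\begin{lemma}\label{ueno}
If $Y$ is cut out by $L$ and has finite stabilizer, then for some $n\ll1$, a section of $nL$ vanishes on $Y\setminus Y^\circ$ but not on $Y$.
\end{lemma}
\begin{proof}
We may assume $k:=\dim Y\geq1$. In suitable linear coordinates on $\Lie A$, the variety $Y$ is generically the graph of an analytic map $\varphi$ of $k$ variables. Differentiate implicitly the equations of Lemma \ref{hilbert}(i). This gives a section $J$ of a bounded multiple of $L$, nonzero on $Y$, such that the graph description holds where $J\neq0$, and the derivatives of $\varphi$ of orders $1$ to $k+2$ are quotients of sections by $J$.

By a theorem of Landsberg \cite{Lan}, a line osculating to order $k+1$ at a general point of a $k$-dimensional analytic submanifold of affine space is locally contained in it. Here the Zariski closure of such a line would be a coset in $Y$. There are countably many abelian subvarieties, and no nonzero one stabilizes $Y$, so this is impossible. Hence the forms $d^i\varphi$, for $2\leq i\leq k+2$, have no common nontrivial zero at the generic point. One of their resultants, whose degree is bounded in terms of $g$, is therefore nonzero on $Y$. It vanishes at the points of $Y\setminus Y^\circ$ where $J\neq0$. We multiply it by a bounded power of $J$.
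\end{proof}

\subsection{Balanced classes}
Let $Y$ have dimension $k$, and let $M$ be an ample real class. For a smooth point $x\in Y(\mathbb C)$, let $P_x$ be the $M$-orthogonal projector of $\Lie A$ onto $T_xY$. Let $\bar P_M$ be its mean for the probability measure proportional to $c_1(M)^k$. The homology class of a $1$-cycle $\zeta$ defines a symmetric homomorphism $b(\zeta):\hat A\to A$, and for $k\geq1$ we have
\begin{equation}\label{matsusaka}
\deg_M(Y)\,\bar P_M=k\,b(M^{k-1}\cdot Y)\circ\phi_M,
\end{equation}
where $\phi_M:A\to\hat A$ is attached to $M$. Up to a scalar, this is Matsusaka's endomorphism \cite[\S5.4]{BL}. In particular, $\bar P_M$ lies in $\End(A)_\RR$ and does not depend on the embedding of $\Qb$ in $\mathbb C$.

Let $\eta_M(Y)$ be the least eigenvalue of $1-\bar P_M$, and put $\eta=\eta_L$. This is the minimum, over unit vectors $v$, of the mean squared distance from $v$ to $T_xY$. It is positive exactly when $Y$ has finite stabilizer, and it equals $1$ for a point. The same description shows that
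\begin{equation}\label{distortion}
\theta N\leq M\leq N\quad\Longrightarrow\quad\theta^g\eta_N(Y)\leq\eta_M(Y)\leq\theta^{-g}\eta_N(Y).
\end{equation}
We say that $M$ is {\it balanced} for $Y$ if $\eta_M(Y)\geq4^{-g}$.

We use $L$ to regard classes as self-adjoint operators. If $0<M\leq L$, then
\begin{equation}\label{coercive}
\deg_MY\geq\eta(Y)\det(M)^{1-1/g}\deg Y.
\end{equation}
Indeed, let $\theta_1\leq\dots\leq\theta_g\leq1$ be the eigenvalues of $M$. Let $p_I$ be the normalized Pl\"ucker coordinates of $T_xY$ in an $L$-orthonormal eigenbasis. The ratio $\deg_MY/\deg Y$ is the mean of $\sum_I|p_I|^2\prod_{i\in I}\theta_i$. The sets $I$ not containing $1$ have total mean weight at least $\eta(Y)$. For them, the product is at least $\det(M)/\theta_1\geq\det(M)^{1-1/g}$.

\begin{proposition}\label{balance}
Let $Y$ be cut out by $L$, of dimension $k\geq1$ and with finite stabilizer. There is a real class $0<M\leq L$, balanced for $Y$, whose determinant $\vartheta$ satisfies
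\[\vartheta\geq\eta(Y)^{2g},\qquad\vartheta L\leq M,\qquad\deg_MY\leq\vartheta^{1-1/(2g)}\deg Y.\]
Moreover, there are an integer $q\leq\deg(A)^C$ and a polarization $M'$, with $q^2M\ll M'\ll q^2M$, which is balanced for each component of $[q]^{-1}Y$ and cuts it out.
\end{proposition}
\begin{proof}
Put $D=\deg A$. We first choose a space of classes in which rounding is possible. Let $\cR_Q$ be the real span of the integral classes between $-QL$ and $QL$. Consider the multilinear operations
\[D(\phi_{N_1}\phi_L^{-1}\phi_{N_2}+\phi_{N_2}\phi_L^{-1}\phi_{N_1}),\qquad\phi_L\,b(N_1\cdots N_{k-1}\cdot Y)\,\phi_L.\]
They send such classes to integral classes of norm at most $(DQ)^C$. The Picard number is at most $g^2$. Iterating $Q\mapsto(DQ)^C$ from $Q=1$, we therefore find $Q\leq D^C$ such that $\cR=\cR_Q$ is stable under both operations. Then $\cR$ is a Jordan algebra with unit $L$. So it is stable under functional calculus and under $(N,N')\mapsto NN'N$. By \eqref{matsusaka}, it contains $Mp(\bar P_M)$ for every ample $M\in\cR$ and every real polynomial $p$.

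Put $\alpha=1-1/(2g)$, and minimize $\deg_M(Y)/\det(M)^\alpha$ over the $M\in\cR$ with $0<M\leq L$. By \eqref{coercive} and comparison with $L$, the minimum is attained and the three inequalities hold. If $\bar P_M$ had an eigenvalue greater than $\alpha$, with spectral projector $\pi$, then $M(1-t\pi)$ would give a smaller value for small $t>0$. So $\eta_M(Y)\geq1/(2g)$.

By \eqref{matsusaka}, $\deg(Y)(1-\bar P_L)$ is an isogeny, so $\eta(Y)\geq D^{-g}$ and $\vartheta\geq D^{-C}$. Rounding in $\cR$ gives $q\leq D^C$ and an integral class $M_1$ with $q^2M/2\leq M_1\leq q^2M$. It is balanced by \eqref{distortion}.

Now let $\pi$ be the projector onto the eigenspaces of $M$ with eigenvalue less than $1$, and let $s$ be its rank. The variation $M(1+t\pi)$ is allowed for both signs of $t$, so $\tr(\pi\bar P_M)=\alpha s$. The determinant of $\pi P_x\pi$ on the image of $\pi$ is at least $1-\tr(\pi(1-P_x))$. Its mean is thus at least $1/2$. Hence $s\leq k$, and
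\[\deg_MY\leq2\tbinom ks\,(M\pi)^s\,(M(1-\pi))^{k-s}\cdot Y.\]
This remains true after replacing $Y,L,M$ by a component of $[q]^{-1}Y$, $q^2L$ and $q^2M$. Let $W\supset Y$ have dimension $w$. By B\'ezout's theorem, the right side does not decrease when $Y$ is replaced by $L^{w-k}\cdot W$. Since $(M\pi)^s\cdot L\pi=0$ and $L(1-\pi)=M(1-\pi)$, we obtain $\deg_MY\ll\deg_MW$. Apply Lemma \ref{criterion} to a polarization of class $6M_1$, and take for $M'$ a bounded multiple of it.
\end{proof}

\section{Heights and small points}

\subsection{Sections of small size}
Symmetric line bundles carry their canonical adelic metrics, which are nef when the bundle is nef. Intersection numbers are normalized by the degree of the base field. For $Y$ of dimension $k$, put
\[h(Y)=\bar L^{k+1}\cdot Y,\qquad\mu(Y)=h(Y)/\deg Y,\qquad\nu(Y)=\mu(Y)+\Lambda.\]
For a point, $\mu$ is the N\'eron--Tate height $\hh$. A section has {\it size at most $t$} if its supremum norm is at most $1$ at all finite places and at most $e^t$ at all infinite places. A section whose logarithmic supremum norms have normalized sum $t$ has a scalar multiple over $\Qb$ of size at most $t+1$. We write $\bar M(t)$ for $\bar M$ with its archimedean norms multiplied by $e^{-t}$. We use the following standard facts.
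\begin{enumerate}
\item[(A)] (B\'ezout.) If a nonzero section $s$ of $nL|_Y$ has size at most $t$, then $h(\dv s)\leq nh(Y)+t\deg Y$.
\item[(B)] (Zhang, \cite{Zh}.) The essential minimum of $\hh$ on $Y$ lies between $\mu(Y)/(k+1)$ and $\mu(Y)$. If $t<\mu(Y)/(k+1)$, some $NL|_Y$ has a nonzero section of size at most $-Nt$. Here $L$ need only be ample.
\item[(C)] (Yuan, \cite{Yu1}.) If $\bar M,\bar N$ are nef on a variety of dimension $u$, and $\bar M^{u+1}>(u+1)\bar M^u\bar N$, then a multiple of $\bar M-\bar N$ has a nonzero section of size at most $0$.
\item[(D)] (Absolute Siegel lemma, \cite{Zh}.) A hermitian vector bundle of rank $n$ and slope $\lambda$ has a nonzero vector over $\Qb$ of height at most $-\lambda+\log n+1$.
\end{enumerate}

\begin{lemma}\label{siegel}
The space $H^0(A,L)$ has a basis of size $\ll\Lambda$. Moreover, let $\Sigma$ be a closed set whose components satisfy $\mu\leq t$, let $I\subset H^0(A,L)$ be the space of sections vanishing on $\Sigma$, and let $0<\varepsilon\leq1$. The elements of $I$ of size at most $C(t+\Lambda)/\varepsilon$ span a subspace $I'$ of codimension at most $\varepsilon H(\Sigma;1)$ in $I$.
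\end{lemma}
\begin{proof}
By Bost \cite{Bo}, the slope of $H^0(A,L)$, with $L^2$ norms at infinity, is $-\frac12h_F(A)+\frac14\log h^0(L)+O(1)$. Let $\ell_v$ be the length of a shortest nonzero period at an infinite place $v$. The mean value inequality gives $\|s\|_\infty^2\ll h^0(L)\max\{1,\ell_v^{-2g}\}\|s\|_2^2$. By the matrix lemma \cite{GR}, the mean of $\ell_v^{-2}$ is $\ll\Lambda$. So (D) gives a nonzero section of size $\ll\Lambda$. Its translates under the theta group span $H^0(A,L)$, which proves the first claim.

Put $n=H(\Sigma;1)$, and suppose that $n'=\dim(I/I')>\varepsilon n$. By (B), the space $I$ is defined by vanishing at $n$ points of height at most $t+1$. Choose $n+n'$ elements of our basis that span a complement of $I'$. On their span, these conditions are $n$ independent linear forms of height $\ll t+\Lambda$. By (D), they have a nonzero solution of size $\ll(t+\Lambda)/\varepsilon$. It lies in $I\setminus I'$, which is a contradiction if $C$ is large.
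\end{proof}

\subsection{Derivatives and the index}
For each place $v$, we use a chart centred at any point $x$ of $A$ and defined on the open unit polydisc. At infinite places, it is the exponential in $L$-orthonormal coordinates. At finite places, it is the translate by $x$ of the formal group of a semistable N\'eron model. On such a chart, or a product of them, a symmetric line bundle $\cD$ has a frame of norm $\exp(-\frac\pi2\cD(w,w))$ if $v$ is infinite. If $v$ is finite, it has a frame of constant norm, because the canonical metric of a translate of $\cD$ is given on the neutral component by its cubical extension \cite{MB}.

\begin{lemma}\label{local}
Let $Y$ be cut out by $L$, of dimension $k\geq1$. There are sections $s_0,\dots,s_k$ of $L$ and a section $\Delta$ of a bounded multiple of $L$, all of size $\ll\nu(Y)$, with the following properties. The set $Y^*=Y\cap\{\Delta\neq0\}$ is nonempty and smooth, $s_0$ does not vanish on it, and $z=(s_i/s_0)_{i\geq1}$ gives local coordinates on it. For every place $v$ and every $v$-adic point $x\in Y^*$, the local inverse of $z$ is analytic on the open polydisc of radius $\rho_v\|\Delta(x)\|_v$ around $z(x)$. It takes its values in the chart at $x$, and $\|s_0\|_v\geq\|s_0(x)\|_v/\epsilon_v$ on its image. Here $\rho_v=\epsilon_v=1$ if $v$ is finite, while $\rho_v=e^{-C\nu(Y)}$ and $\epsilon_v=2$ otherwise.
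\end{lemma}
\begin{proof}
Apply Lemma \ref{siegel} to $Y$ and $2n_0L$. Suppose that $I'$ does not generate the conormal space of $Y$ at the generic point. By Lemma \ref{hilbert}, some equation $f\in H^0(n_0L)$ of $Y$ has its differential outside the span of those of $I'$. The multiples of $f$ then give $\dim(I/I')\geq H(Y;n_0)\gg H(Y;2n_0)$. This is false if $\varepsilon$ is a small constant. So $Y$ has equations $f_1,\dots,f_{g-k}\in H^0(2n_0L)$ of size $\ll\nu(Y)$ with generically independent differentials. Choose the $s_i$ in the basis of Lemma \ref{siegel}, so that the $z_i$ are algebraically independent on $Y$.

Let $\Omega$ be an invariant $g$-form, equal to $a_v\,dw$ in the charts. By the definition of $h_F$ and the bound $h_F\geq-C$ (see \cite{GR}), we can scale $\Omega$ over $\Qb$ so that $|a_v|=1$ at finite places and $|\log|a_v||\ll\Lambda$ at infinite places. Put $\Phi=(f/s_0^{2n_0},z)$ and
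\[\Delta_0=s_0^{\,g(2n_0+1)+1}\,d\Phi_1\wedge\dots\wedge d\Phi_g/\Omega.\]
In a chart, $a_v\Delta_0/s_0$ is a fixed integral polynomial in the $s_i$, the $f_i$ and their first derivatives. So $\Delta_0$ is a global section, and $\|\Delta_0\|_v\leq B_v\|s_0\|_v$, where $B_v=1$ at finite places and $B_v=e^{C\nu(Y)}$ otherwise.

Put $\lambda=\|\Delta_0(x)\|_v/B_v^2$. By Cauchy's estimates, the stated bound on $s_0$ holds on the polydisc of radius $\lambda^C$ in the chart. There $\Phi$ is bounded by $\lambda^{-C}$, and its Jacobian at the centre is at least $\lambda^C$ in absolute value. The inverse function theorem inverts $\Phi$ on a polydisc whose radius is a bounded power of $\lambda$. We restrict the inverse to $f=0$, and take for $\Delta$ a bounded power of $\Delta_0$.
\end{proof}

Let $X=Y_1\times\dots\times Y_m$, where $m\leq g$ and each $Y_i$ is as in Lemma \ref{local}. Put
\[X^*=\prod Y_i^*,\qquad u=\dim X,\qquad\Pi=\prod\deg Y_i.\]
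For positive integers $\bn=(n_i)$, put $L_\bn=\sum n_iL_i$, where $L_i=\mathrm{pr}_i^*L$. The {\it weight} of a multi-index $\alpha=(\alpha_1,\dots,\alpha_m)$ is $\sum|\alpha_i|/n_i$. The {\it index} of a section at $x\in X^*$ is the least weight of a nonzero Taylor coefficient.

\begin{lemma}\label{index}
Let $\cD$ be a symmetric line bundle on $A^m$ with $-L_\bn\leq\cD\leq L_\bn$. If a nonzero section of $\cD|_X$ has size at most $t$, and index $\sigma$ at $x\in X^*$, then
\[\hh_\cD(x)\geq-t-C\sum n_i-C\sigma\max_i n_i\big(\hh(x_i)+\nu(Y_i)\big).\]
\end{lemma}
\begin{proof}
A nonzero coefficient of least weight, with multi-index $\alpha$, is a well-defined algebraic element of the fibre of $\cD$ at $x$. By Cauchy's estimates, its norm is at most $\prod_i(\rho_{i,v}\|\Delta_i(x_i)\|_v)^{-|\alpha_i|}$, with an extra factor $\exp(t+C\sum n_i)$ at infinite places. We sum the logarithms over all places.
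\end{proof}

The next statement is the intersection-theoretic part of Faltings' product theorem \cite{Fa}, with all components counted together. Degrees and heights on $X$ refer to $\sum L_i$.

\begin{proposition}\label{locus}
Let $F$ be a nonzero section of $L_\bn|_X$ of size at most $t$, where $t\geq\sum n_i\nu(Y_i)$, and let $0<\sigma\leq1$. The points of $X^*$ where $F$ has index at least $\sigma$ are covered by a finite family $\cZ$ of subvarieties $Z\subsetneq X$, such that $F$ has index at least $\sigma/2$ on each $Z\cap X^*$, and
\[\sum_{Z\in\cZ}\deg Z\ll\sigma^{-u}\Pi,\qquad\sum_{Z\in\cZ}h(Z)\ll\sigma^{-u}\Pi\,t/\min n_i.\]
\end{proposition}
\begin{proof}
Put $s=\prod s_{0,i}^{n_i}$. For $\alpha$ of weight at most $1$, let
\[F_\alpha=s\prod_i\Delta_i^{|\alpha_i|}\cdot\frac1{\alpha!}\,\partial_z^\alpha(F/s).\]
By Lemma \ref{local}, its norm on $X^*$ is at most $1$ at finite places and at most $e^{Ct}$ at infinite places. So it extends to the normalization of $X$. After multiplication by powers of the $s_{0,i}$, all the $F_\alpha$ are sections of size $\ll t$ of one bounded multiple of $L_\bn$.

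Let $X_\tau\subset X^*$ be the locus of index at least $\tau$, and put $\tau_j=\sigma/2+j\sigma/(2u)$ for $0\leq j\leq u$. These $u+1$ loci have dimension less than $u$. So every point of $X_\sigma$ lies on a common component of some $X_{\tau_j}$ and $X_{\tau_{j+1}}$. Let $\cZ$ consist of the closures of such components. It suffices to treat those with given $j$ and given codimension $c$.

Let $m_Z$ be the length along $Z$ of the scheme defined by the $F_\alpha$ of weight less than $\tau_j$. Let $w_Z$ be the minimum of $\prod n_i^{e_i}$ over the $(e_i)$ with $\sum e_i=\dim Z$ and $Z\cdot\prod L_i^{e_i}>0$. For a minimizing $(e_i)$, we can choose $e_i$ coordinates on each $Y_i$ which together form a transcendence basis on $Z$. The derivatives of weight at most $\sigma/(2u)$ in the other $c$ coordinates send the ideal of our scheme into that of $Z$. Counting these derivatives gives
\[m_Z\gg\sigma^u\,w_Z^{-1}\prod n_i^{\dim Y_i}.\]

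Now cut $c$ times by general linear combinations of these $F_\alpha$. Before each cut, discard the components that miss $X^*$ or lie in the closure of $X_{\tau_j}$. None of them contains one of our $Z$. We can take roots of unity as coefficients, so that the sizes remain $\ll t$. The resulting cycle dominates $\sum m_ZZ$. Since $\mu_{L_\bn}(X)\ll t$, fact (A) gives
\[\sum m_Z\deg_{L_\bn}Z\ll\Pi\prod n_i^{\dim Y_i},\qquad\sum m_Zh_{L_\bn}(Z)\ll t\,\Pi\prod n_i^{\dim Y_i}.\]
We conclude because $\deg_{L_\bn}Z\geq w_Z\deg Z$, and $\mu(Z)\ll\mu_{L_\bn}(Z)/\min n_i$ by (B).
\end{proof}

\subsection{Heights of translates}

\begin{proposition}\label{height}
Let $Y$ be cut out by $L$, of dimension $k\geq1$, and let $L$ be balanced for $Y$. Then $\mu(Y-\gamma)\gg1$ for all $\gamma\in A(\Qb)$. The function $\gamma\mapsto\mu(Y-\gamma)$ is polynomial of degree two, and its quadratic part lies between $4^{-g}\hh$ and $g\hh$.
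\end{proposition}
\begin{proof}
For the first claim we may take $\gamma=0$. Let $\tilde Y$ be a resolution of $Y$ on which the Gauss map is a morphism. On $\tilde Y^2$, of dimension $u=2k$, put
\[\bar\cN=\bar L_1+\bar L_2,\qquad\bar\cQ=(x+y)^*\bar L-\bar\cN,\qquad\langle a,b\rangle=a\cdot b\cdot(\bar\cN+\tfrac12\bar\cQ)\cdot\bar\cN^{u-2}.\]
The bundles $\bar\cN\pm\bar\cQ$ are nef, and $\cN$, $\cN+\frac12\cQ$ are big. By the arithmetic Hodge index theorem \cite{YZ}, this form is negative semidefinite on the integrable bundles of degree zero against $(\cN+\frac12\cQ)\cN^{u-2}$.

At each infinite place, let $\varphi(x,y)=\tr(P_xP_y)$. The eigenvalues of $c_1(\cQ)$ relative to $c_1(\cN)$ are $\pm\lambda_1,\dots,\pm\lambda_k$, with $\sum\lambda_i^2=\varphi$. Put $a=1/(u(u-1))$. Then
\[c_1(\cQ)c_1(\cN)^{u-1}=0,\qquad c_1(\cQ)^2c_1(\cN)^{u-2}=-2a\varphi\,c_1(\cN)^u.\]
So the mean $\bar\varphi$ is rational and independent of the place, and $\bar\cM=\bar\cQ+a\bar\varphi\bar\cN$ has degree zero. Let $\mathcal O(\varphi)$ be the trivial bundle with $\|1\|=e^{-\varphi}$ at infinity. We have
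\begin{gather*}
\langle\bar\cM,\mathcal O(\varphi)\rangle=-a\Var(\varphi)\,\cN^u,\\
|\langle\bar\cM,\bar\cM\rangle|\ll\mu(Y)\,\cN^u,\qquad|\langle\mathcal O(\varphi),\mathcal O(\varphi)\rangle|\ll\cN^u,
\end{gather*}
where the variance is averaged over the places. The first bound follows by expanding in $\bar\cN\pm\bar\cQ$. For the second, $\varphi$ comes from a fixed smooth function on the square of the Grassmannian, so $\pm dd^c\varphi$ is dominated by a bounded multiple of the Pl\"ucker forms. By Lemma \ref{hilbert}(i), the Gauss map is given by sections of a bounded multiple of $L$, and the bound follows.

The Cauchy--Schwarz inequality now gives $\mu(Y)\gg\Var(\varphi)^2$. Let $G$ be the covariance operator of $P_x$ on the space of hermitian operators, which has dimension $g^2$. Then $\Var(\varphi)\geq\tr(G^2)\geq(\tr G)^2/g^2$, and $\tr G=\tr(\bar P_L-\bar P_L^2)\geq4^{-g}$. This proves the first claim.

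The translate of $\bar L$ by $\gamma$ is the sum of $\bar L$, a term additive in $\gamma$, and the constant $\hh(\gamma)$. So $h(Y+\gamma)$ is polynomial in $\gamma$. It is also a Weil height for the Deligne pairing of $k+1$ copies of $(x+\gamma)^*L$ along $Y\times A\to A$. Integration along the fibres shows that this pairing has class $(k+1)\deg(Y)\,L(1-\bar P_L)$. A bounded polynomial function is constant. Hence $h(Y+\gamma)$ is, up to a constant, the N\'eron--Tate height of that line bundle, and the second claim follows.
\end{proof}

\begin{corollary}\label{ball}
Keep these assumptions. Let $\gamma\in A(\Qb)$ and $t=\mu(Y-\gamma)$. An $n$-free subset of $Y$ has $\ll(1+\Lambda/t)^kn^{k-1}\deg Y$ points $x$ with $\hh(x-\gamma)\leq t/(4g)$.
\end{corollary}
\begin{proof}
Translate, and replace $L$ by a bounded multiple. We may then assume that $\gamma=0$ and, by Proposition \ref{height}, that $t$ exceeds a large constant. By (B), some $NL|_Y$ has a nonzero section of size at most $-Nt/(2g)$. By Lemma \ref{index}, its index is $\gg t/(t+\Lambda)$ at the points considered, if they lie in $Y^*$. By Proposition \ref{locus}, all these points lie on $\dv\Delta$ or on proper subvarieties of total degree $\ll(1+\Lambda/t)^k\deg Y$. We apply \eqref{upper}.
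\end{proof}

\section{Vojta's method for finite sets}

Let $\Theta\geq2$ be an integer and $0<\tau\leq1$. In the next two lemmas, $Y_1,\dots,Y_m$ have positive dimension and are cut out by $L$, with $m\leq g$. The sets $T_i\subset Y_i^*$ are $1$-free, the $R_i$ are powers of $2$, and
\begin{equation}\label{standing}
|T_i|\geq\frac{\deg Y_i}\Theta,\quad R_i\leq\hh<2R_i\text{ on }T_i,\quad\nu(Y_i)\leq\Theta\tau R_i,\quad R_i\leq\tau R_{i+1}.
\end{equation}
Our aim is to find an index $i$ and $W\subsetneq Y_i$ with
\begin{equation}\label{goal}
|T_i\cap W|\geq\Theta^{-C}\deg W,\qquad\mu(W)\leq\Theta^C\tau R_i.
\end{equation}
It is enough to cover a proportion $\Theta^{-C}$ of $T_i$ by subvarieties $W\subsetneq Y_i$ such that
\begin{equation}\label{family}
\sum_W\Big(\deg W+\frac{h(W)}{\tau R_i}\Big)\leq\Theta^C\deg Y_i.
\end{equation}
Indeed, one term of this sum is then at most $\Theta^C|T_i\cap W|$, and $|T_i\cap W|\ll\deg W$ by \eqref{upper}.

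\subsection{A Roth lemma for grids}

\begin{lemma}\label{roth}
Let $n_i=N/R_i$ be positive integers. Let $F$ be a nonzero section of $L_\bn|_X$ of size at most $\Theta\tau N$. Assume that $F$ has index at least $1/\Theta$ on a subset $G\subset\prod T_i$ of proportion at least $1/\Theta$. Then \eqref{goal} holds for some $i$ and some $W\subsetneq Y_i$.
\end{lemma}
\begin{proof}
We use induction on $m$. Proposition \ref{locus} gives a family $\cZ$ covering $G$, of total degree at most $\Theta^C\Pi$ and total height at most $\Theta^C\tau R_m\Pi$.

Let $i<m$. As $T_i$ is $1$-free, the sections of $3L$ vanishing on $T_i$ surject onto the sum of the cotangent spaces of $A$ at its points. By Lemma \ref{siegel}, those of size at most $\Theta^CR_i$ generate the cotangent space at all but a proportion $1/(2m\Theta)$ of these points. Remove from $G$ the points with such an exceptional coordinate. At least half of $G$ remains.

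Pull these equations back to $X$, and multiply them by small bases on the other factors. They become sections of $3\sum L_i$ of size at most $\Theta^C\tau R_m$. Starting from $\cZ$, we repeatedly cut each component by one of these sections that does not vanish on it, as long as there is one. At most $u$ successive cuts occur. By (A), the bounds on the total degree and height keep the same form. Let $x'$ be in the projection of $G$ to $\prod_{i<m}T_i$. It is an isolated zero of our equations, so every component $\{x'\}\times W$ of a fibre $Z_{x'}$, with $Z\in\cZ$, occurs in the result. Since $h(\{x'\}\times W)\geq h(W)$, we get
\[\sum_{x'}\sum_W\Big(\deg W+\frac{h(W)}{\tau R_m}\Big)\leq\Theta^C\Pi.\]

A proportion at least $1/(4\Theta)$ of the points of $\prod_{i<m}T_i$ have at least $|T_m|/(4\Theta)$ points of $G$ above them. Their number is at least $\Theta^{-C}\Pi/\deg Y_m$. So for at least half of them, the inner sum is at most $\Theta^C\deg Y_m$. Call this set $G'$. If for some $x'\in G'$ all the $W$ differ from $Y_m$, we have \eqref{family} with $i=m$. This is always the case when $m=1$.

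Otherwise, $F$ has index at least $1/(2\Theta)$ along $\{x'\}\times Y_m^*$ for every $x'\in G'$. By (B), we can choose $y\in Y_m^*$ with $\hh(y)\leq\nu(Y_m)$ and $F(\cdot,y)\neq0$. A scalar multiple of $F(\cdot,y)$ has size at most $\Theta\tau N+n_m\nu(Y_m)+1\leq3\Theta\tau N$. Its index on $G'$ is at least $1/(2\Theta)$. The induction hypothesis applies, with $8\Theta$ in place of $\Theta$.
\end{proof}

\subsection{The auxiliary section}
We give $A(\Qb)\otimes\RR$ the norm $|\cdot|=\hh^{1/2}$. Using a different real endomorphism on each factor makes the aperture $\varepsilon_0$ below independent of the varieties.

\begin{lemma}\label{vojta}
There is $\varepsilon_0>0$, depending only on $g$, with the following property. Assume \eqref{standing}, with $m=g$ and $\tau\leq\Theta^{-C}$. Let $\psi_i\in\End(A)_\RR$ be such that $\psi_i^*L$ is balanced for $Y_i$ and lies between $L/(\Theta R_i)$ and $\Theta L/R_i$. Assume that there is a unit vector $\xi$ with $|\psi_ix-\xi|<\varepsilon_0$ for all $i$ and all $x\in T_i$. Then \eqref{goal} holds for some $i$ and some $W\subsetneq Y_i$.
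\end{lemma}
\begin{proof}
A small perturbation, which affects only the constants, makes the $\psi_i$ rational. Let $0\leq\cM\leq\cN$ be the classes on $A^g$ with
\[\hh_\cN(x)=\sum|\psi_ix_i|^2,\qquad\hh_\cM(x)=\hh_\cN(x)-\frac1g\Big|\sum\psi_ix_i\Big|^2.\]
Let $Q_i$ be the $L$-orthogonal projector onto the orthogonal complement of $\psi_i(T_{x_i}Y_i)$. The identity $\det(1-J^*J)=\det(1-JJ^*)$, applied to $J(v)=g^{-1/2}\sum v_i$, shows that on $X$
\[c_1(\cM)^u=\det\Big(\frac1g\sum Q_i\Big)\,c_1(\cN)^u.\]
This determinant is at least $g^{-g}$ times the mixed discriminant of $Q_1,\dots,Q_g$. The mixed discriminant is multilinear and monotone on semipositive operators. The $Q_i$ are independent, and their means are $\gg1$ because the classes are balanced. So $\cM^u\cdot X\geq c\,\cN^u\cdot X$, with $0<c\leq1$ depending only on $g$.

Fix a rational $0<\varepsilon<c/(g^2+1)$, and put $\cD=\cM-\varepsilon\cN$. By (B) and \eqref{standing}, we have $\mu_\cN(X)\leq t:=C\Theta^2\tau$. Hence, on $X$,
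\[\bar\cM(t)^{u+1}\geq(u+1)tc\,\cN^u,\qquad\bar\cM(t)^u\bar\cN\leq(u+1)t\,\cN^u.\]
By (C), for sufficiently divisible $N$, there is a nonzero section $F$ of $N\cD|_X$ of size at most $tN$.

Take $\varepsilon_0^2=\varepsilon/8$. On $\prod T_i$ we have $\hh_\cM\leq g\varepsilon_0^2$ and $\hh_\cN\geq g/4$, so $\hh_\cD\leq-\varepsilon/8$. Apply Lemma \ref{index} with $n_i=2\Theta N/R_i$, noting that $\sum n_i\leq\sum n_i\nu(Y_i)\ll\Theta^2\tau N$. As $\tau$ is small, the index of $F$ is $\gg1/\Theta$ on all of $\prod T_i$.

The class $L_\bn-N\cD$ is ample. By (B), after replacing $N$ by a multiple and $F$ by a power, it has a nonzero section on $X$ of size at most $\tau N$. We multiply $F$ by this section and apply Lemma \ref{roth}, with a bounded power of $\Theta$.
\end{proof}

\subsection{Counting the ranges of height}

\begin{proposition}\label{large}
Let $\Theta\geq2^{r+1}$. Let $S\subset Y$ be a $\Theta$-free set, contained in a group of rank at most $r$. Assume that, for some $C_0$ depending only on $g$, every $W\subset Y$ and every integer $\Theta'\geq\Theta$ satisfy
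\begin{equation}\label{hyp}
|S\cap W|\geq\deg(W)/\Theta'\quad\Longrightarrow\quad\eta(W)\geq\Theta'^{-C_0}.
\end{equation}
Put $S_j=\{x\in S:2^j\leq\hh(x)<2^{j+1}\}$. Then at most $C^{r+1}\log\Theta$ integers $j$ satisfy both $2^j\geq\nu(Y)$ and $|S_j|\geq\deg(Y)/\Theta$.
\end{proposition}
\begin{proof}
Let $\tau=\Theta^{-C_1}$, where $C_1$ will be chosen at the end in terms of $g$. Consider a set $J$ of such integers, with $2^j\geq\nu(Y)/\tau$ and with consecutive ratios $2^{j'-j}\geq1/\tau$. It suffices to show that $|J|\leq C^{r+1}$.

Call $W\subset Y$ a {\it carrier of level $\Theta'$} for $j$ if $|S_j\cap W|\geq\deg(W)/\Theta'$ and $\nu(W)\leq\Theta'\tau2^j$. Thus $Y$ is a carrier of level $\Theta$ for each $j\in J$. If $\Theta'\tau<1$, a carrier cannot be a point.

Suppose that some indices $j\in J$ have carriers $W_j$ of level $\Theta'\geq\Theta$, with $\tau\leq\Theta'^{-C}$. We claim that all but $C^{r+1}$ of them have a carrier of level $\Theta'^C$ strictly contained in $W_j$.

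By Lemma \ref{criterion}, there is a power of two $a\leq\Theta'^C$ such that $aL$ cuts out every $W_j$, and $S$ is $1$-free for $aL$. To prove the claim, we may work with $aL$ and $R_j=a2^j$, since this only changes the levels by bounded powers. If half of $S_j\cap W_j$ lies outside $W_j^*$, the components of $\dv\Delta_j$ satisfy \eqref{family} by (A), and we get a smaller carrier. For the other indices, put $T_j=S_j\cap W_j^*$.

By \eqref{hyp} and Proposition \ref{balance}, there is a class $M_j$, balanced for $W_j$, with $\Theta'^{-C}L\leq M_j\leq L$. Let $\psi_j\in\End(A)_\RR$ be its positive square root, so that $\psi_j^*L=M_j$. The sets $\psi_jT_j$ lie in the $\End(A)_\RR$-module generated by $S$, whose dimension is at most $2g^2r$. Fix an $\varepsilon_0/2$-net of its unit sphere with at most $C^{r+1}$ elements. The squared norms of the elements of $\psi_jT_j$ lie between $\Theta'^{-C}R_j$ and $2R_j$. So we can shrink $T_j$ by a factor $C^{r+1}\log\Theta'\leq\Theta'^C$, and rescale $\psi_j$, to bring $\psi_jT_j$ within $\varepsilon_0$ of one element $\xi_j$ of the net. By Lemma \ref{vojta}, among any $g$ indices with the same $\xi_j$, one has a smaller carrier. This proves the claim.

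We apply the claim at most $g$ times. All the levels are bounded powers of $\Theta$, with exponents independent of $C_1$. So we can choose $C_1$ to make every step valid. No index survives, since carriers are never points. Hence $|J|\leq gC^{r+1}$.
\end{proof}

\section{Bounding the cosets through interpolation}

\subsection{Torsion points}
This is the only place where Galois theory enters, through \cite[Proposition 4.2]{GM}. For a fixed projectively normal polarization $L_0$ on an abelian variety $A_0$, that result says the following. If $Y\subset A_0$ is cut out by $dL_0$ and is not a torsion coset, then a hypersurface of degree $\ll_{A_0,L_0}d$ contains the torsion points of $Y$ but not $Y$.

\begin{lemma}\label{torsion}
There is $c_A\geq2$, valid for $A$ and all its abelian subvarieties, with the following property. For every polarization $L$, and every $Y$ of dimension $k$ which is cut out by $L$ and is not a coset,
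\[H(Y\cap\Ators;n)\leq c_A\,n^{k-1}\deg Y\quad\text{for all }n\geq1.\]
\end{lemma}
\begin{proof}
Only finitely many isogeny classes occur, and we fix a pair $(A_0,L_0)$ in each. By approximating a real square root with a rational endomorphism, we find an isogeny $\psi:A_0\to A$ and an integer $d$ with $dL_0\leq\psi^*L\leq2dL_0$. The bundle $2(3dL_0-\psi^*L)$ is base point free, so the components of $\psi^{-1}Y$ are cut out by $6dL_0$. We apply the quoted result and Lemma \ref{descent}.
\end{proof}

\subsection{The obstructing hypersurface}
In this subsection, $\Gamma$ is any group of rank at most $r$. Let $\omega(Y,L,\Gamma)$ be the least $n\geq1$ such that a section of $nL$ vanishes on $Y\cap\Gamma$ but not on $Y$. We call $Y$ {\it $\Theta$-rich} if $Y^\circ\cap\Gamma$ contains a $\Theta$-free set of at least $\deg(Y)/\Theta$ points. We call $(L,\Gamma)$ {\it $\kappa$-discrete} if $\hh\geq(2^r\Lambda)^\kappa$ on the non-torsion points of $\Gamma$.

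\begin{proposition}\label{induction}
There is $\kappa\ll1$ such that the following statements hold with $\Xi=2^r\Lambda$ in general, and with $\Xi=2^rc_A$ if $(L,\Gamma)$ is $\kappa$-discrete.
\begin{enumerate}
\item[(I)] If $\dim Y\geq1$, and $L$ cuts out $Y$ and is balanced for it, then $\omega(Y,L,\Gamma)\leq\Xi^C$.
\item[(II)] If $Y$ is $\Theta$-rich, with $\Theta\geq2$, then $\eta(Y)\geq(\Xi\Theta)^{-C}$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use induction on $k=\dim Y$, for all $(L,\Gamma)$ at once. The constants $C$ and $\kappa$ increase at each step. Statement (II) is trivial for $k=0$.

\medskip\noindent
{\it Step 1: (II) in dimension less than $k$ implies (I) in dimension $k$.} Let $n_0\leq n<\omega(Y,L,\Gamma)$. Then $H(Y\cap\Gamma;n)=H(Y;n)\gg n^k\deg Y$. We may assume that $n$ exceeds a large constant. By Lemma \ref{ueno} and \eqref{upper}, there is then an $n$-free set $S\subset Y^\circ\cap\Gamma$ with
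\begin{equation}\label{many}
|S|\gg n^k\deg Y.
\end{equation}
Choose $\gamma_0$ in the divisible hull of $\Gamma$, close to the point of $\Gamma\otimes\RR$ where the function of Proposition \ref{height} is minimal. Put $\mu_0=\mu(Y-\gamma_0)\gg1$ and $\nu_0=\mu_0+\Lambda$. Then
\[\mu(Y-\gamma)\gg\mu_0+\hh(\gamma-\gamma_0)\qquad(\gamma\in\Gamma).\]
Divide $S$ into shells according to the dyadic range of $\hh(x-\gamma_0)$, grouping together the shells below $\mu_0$. Each part is covered by $C^{r+1}$ of the balls of Corollary \ref{ball}. So each shell with $2^j\geq\nu_0$ has at most $C^{r+1}n^{k-1}\deg Y$ points.

In the same way, the remaining inner part of $S$ has at most
\[C^{r+1}(\nu_0/\mu_0)^{k+1}n^{k-1}\deg Y\]
points. This is at most $\Xi^Cn^{k-1}\deg Y$, except possibly in the discrete case with $\mu_0\leq\Lambda$. In that case, the differences of inner points have height less than $16\Lambda$, so they are torsion if $\kappa\geq5$. Lemma \ref{torsion}, applied to a translate of $Y$, then gives the same bound.

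We apply Proposition \ref{large} to $S-\gamma_0\subset Y-\gamma_0$, with $\Theta_i=2^i\lceil2\Xi\rceil(n+1)$ for $i\geq0$. Condition \eqref{hyp} holds for $Y-\gamma_0$ because $L$ is balanced. For proper subvarieties it follows from (II), since $\eta$ is invariant under translation. Sorting the outer shells by cardinality, we bound their contribution by
\[C^{r+1}\Big(n^{k-1}\log\Theta_0+\sum_{i\geq0}\frac{\log\Theta_{i+1}}{\Theta_i}\Big)\deg Y.\]
The series is bounded. Comparison with \eqref{many} gives $n\leq\Xi^C\log(\Xi n)$, hence $n\leq\Xi^C$.

\medskip\noindent
{\it Step 2: (II) in dimension $k$.} Take first $\Xi=2^r\Lambda$. By Lemma \ref{criterion}, we may assume that $Y$ is cut out by $L$, at the cost of replacing $\Theta$ by $\Theta^C$ and $\Lambda$ by $\Lambda+C\log\Theta$. Its stabilizer is finite, since $Y^\circ\neq\emptyset$. Take $M,\vartheta,q,M'$ from Proposition \ref{balance}. Let $Y'$ be a component of $[q]^{-1}Y$, and put $L'=[q]^*L$ and $\Gamma'=[q]^{-1}\Gamma$. Both $\Lambda(A,L')$ and $\Lambda(A,M')$ are $\ll\Lambda$. By pulling back, we get a set $S'\subset Y'^\circ\cap\Gamma'$ which is $(\Theta+1)$-free for $L'$ and has at least $\deg_{L'}(Y')/\Theta$ points.

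By (I) for $(Y',M',\Gamma')$, the set $S'$ lies on a divisor of $Y'$ of class $\beta M'$, with $\beta\leq(\Xi\Theta)^C$. Put $\alpha=1-1/(2g)$. The components $W$ of this divisor satisfy
\[\sum_W\big(\deg_{L'}W+\vartheta^{-\alpha}\deg_{q^2M}W\big)\ll\beta\deg_{L'}Y'\leq\beta\Theta|S'|.\]
One term is therefore $\ll\beta\Theta|S'\cap W|$. This $W$ is $(\Xi\Theta)^C$-rich for $(L',\Gamma')$, so $\eta(W)\geq(\Xi\Theta)^{-C}$ by induction. By \eqref{coercive} and \eqref{upper}, we also have
\[\eta(W)\,\vartheta^{1-1/g}\leq\frac{\deg_{q^2M}W}{\deg_{L'}W}\leq(\Xi\Theta)^C\vartheta^\alpha.\]
Hence $\vartheta\geq(\Xi\Theta)^{-C}$, and (II) follows from \eqref{distortion}.

In the discrete case, we may assume that $c_A\leq\Lambda$ and $\Theta\leq\Lambda$, since otherwise the general bound suffices. The general case gives $\vartheta\geq(2^r\Lambda)^{-C}$. Moreover, $\hh_{L'}(x)=\hh(qx)$ and $\hh_{M'}(x)\gg\vartheta\hh(qx)$. After increasing $\kappa$, the pairs $(M',\Gamma')$ and $(L',\Gamma')$ are therefore discrete enough for the statements already proved. We repeat the argument with $\Xi=2^rc_A$.
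\end{proof}

\begin{proposition}\label{obstruct}
Let $Y$ be cut out by $L$, and assume that it is not a coset. Then
\[\omega(Y,L,\Gamma)\leq(2^r\Lambda)^C.\]
Let $B$ be the neutral component of its stabilizer, and $B'$ the orthogonal complement of $B$. If $(L,B'\cap(\Gamma+B))$ is $\kappa$-discrete, for a suitable $\kappa\ll1$, then $\omega(Y,L,\Gamma)\leq(2^rc_A)^C$.
\end{proposition}
\begin{proof}
Suppose first that $B=0$. As for \eqref{many}, either $\omega(Y,L,\Gamma)\ll1$ or $Y$ is $C$-rich. In the second case, (II) shows that $\vartheta\geq(2^r\Lambda)^{-C}$ in Proposition \ref{balance}. As in Step 2, statement (I) applies to $(Y',M',\Gamma')$, in both the general and the discrete case. Since $M'\ll q^2L$, Lemma \ref{descent} gives the result.

In general, consider the addition map $\psi:B\times B'\to A$. The bundle $\psi^*L$ is the exterior product of $L|_B$ and $L|_{B'}$. A component of $\psi^{-1}Y$ has the form $B\times Y_1$, where $Y_1$ has positive dimension and finite stabilizer. Expanding the equations in a basis of $H^0(B,L)$ shows that $Y_1$ is cut out by $L|_{B'}$.

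If $X$ is a zero locus of sections of $L$ with $Y$ as a component, then $B$ is a component of $\bigcap_{y\in Y}(X-y)$. So $\deg B\ll\deg A$, and $\deg\psi\leq h^0(B,L)^2\ll\deg(A)^2$. We also have $h_F(B)+h_F(B')\leq h_F(A)+\frac12\log\deg\psi$ and $h_F(B)\geq-C$. Hence $\Lambda(B',L)\ll\Lambda$. The group $B'\cap(\Gamma+B)$ has rank at most $r$. We apply the first case to this group and to $Y_1$, and then Lemma \ref{descent} to $\psi$.
\end{proof}

\subsection{Proof of the main theorems}
We follow the double induction of \cite{AV,GM}. Assume that $V\neq A$, put $\delta=\delta(V)$, and let $\Sigma$ be either $V\cap\Gamma$ or $V^\circ\cap\Gamma$. Suppose that an integer $\beta\geq1$ satisfies
\begin{equation}\label{beta}
\omega(Y,aL,\Gamma)\leq\beta
\end{equation}
whenever $\delta\leq a\leq\delta\beta^g$ and $Y\subset V$ is cut out by $aL$, meets $\Sigma$, and is not a coset. Put $\theta=\delta\beta^g$.

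\begin{lemma}\label{final}
For every $W\not\subset\overline\Sigma$, a section of $\theta L$ vanishes on $W\cap\Sigma$ but not on $W$. Moreover, the $j$-dimensional components of $\overline\Sigma$ have total degree at most $\theta^{g-j}\deg A$.
\end{lemma}
\begin{proof}
Suppose that the first claim fails. Then $W\subset V$ and $W$ meets $\Sigma$. Let $X_i\subset V$ be the zero locus of the sections of $\delta\beta^iL$ that vanish on $W$. Let $Y\supset W$ be a component of $X_i$, with $i<g$. Since $\Ators\subset\Gamma$, a coset in $V$ that meets $\Sigma$ lies in $\overline\Sigma$. So $Y$ is not a coset. By \eqref{beta}, a section of $\delta\beta^{i+1}L$ vanishes on $Y\cap\Gamma$ but not on $Y$. By our assumption, it vanishes on $W$. Thus the largest dimension of a component of $X_i$ containing $W$ drops $g$ times, which is absurd.

Now start from the list consisting of $A$. As long as a member $W$ is not contained in $\overline\Sigma$, replace it by the components of the divisor given by the first claim. By B\'ezout's theorem, $\sum\theta^{\dim W}\deg W$ does not increase. The final list has union $\overline\Sigma$, and so it contains every component of $\overline\Sigma$.
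\end{proof}

\begin{proof}[Proof of Theorem \ref{effective}]
For $a\leq\delta\beta^g$, we have $\Lambda(A,aL)\leq\Lambda(A,\delta L)+g^2\log\beta$. By Proposition \ref{obstruct}, condition \eqref{beta} therefore holds for some $\beta\leq(2^r\Lambda(A,\delta L))^C$. Apply Lemma \ref{final} to $\Sigma=V\cap\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{effective}, we may assume that $\delta$ is large in terms of $A,L,\Gamma$. The height has a positive lower bound on $\Gamma\setminus\Ators$, and $\Lambda(A,aL)$ grows only logarithmically with $a$. So $(aL,\Gamma)$ is $\kappa$-discrete for all $a\geq\delta$.

Take $\Sigma=V^\circ\cap\Gamma=V_\Gamma^0$. A subvariety of $V$ that meets $\Sigma$ has finite stabilizer. By Proposition \ref{obstruct}, condition \eqref{beta} holds with $\beta\leq(2^rc_A)^C$. Hence $|V_\Gamma^0|\ll_{A,L,\Gamma}\delta^g$. By Theorem \ref{effective}, the number of components of positive dimension is $\ll_{A,L,\Gamma}\delta^{g-1}(\log\delta)^C$. This proves (i).

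For (ii), take $\Sigma=V\cap\Gamma$. Modulo torsion, $B'\cap(\Gamma+B)$ is the image of $\Gamma$ under the projector onto $B'$ along $B$. This projector restricts to an idempotent of $\End(A_1)_\QQ$, which is a product of division algebras. So only finitely many images occur as $B$ varies, and each is finitely generated. For large $\delta$, the discreteness condition of Proposition \ref{obstruct} thus holds for every $B$. We again have $\beta\leq(2^rc_A)^C$, and Lemma \ref{final} concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{curves}]
Take $V=Y$, so that $\delta\leq\deg Y$. If $A$ is simple, take instead a hypersurface $V\supset Y$ with $\delta\ll\deg(Y)^{1/(g-1)}$, which exists by \eqref{upper}. In both cases $V=V^\circ$, and $\Sigma=V\cap\Gamma$ is finite. The preceding proofs give $\beta\ll_{A,L,\Gamma}1$. Lemma \ref{final} with $W=Y$ and B\'ezout's theorem give $|Y\cap\Gamma|\leq\theta\deg Y$.
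\end{proof}

\subsection{Optimality}
Let $B\subsetneq A$ be an abelian subvariety of dimension $j$, and put $V=[d]^{-1}B$. Then $V_\Gamma=V$, $\delta(V)\leq d^2\delta(B)$ and $\deg V=d^{2(g-j)}\deg B$. As in \cite{GM}, the exponent $g-j$ therefore cannot be lowered. Taking $B=0$ shows that Theorem \ref{main}(i) is optimal for every $A$ and $\Gamma$.

Torsion is not the only source of such examples. Suppose that $A(K)$ is Zariski dense. It then contains an $n$-free set $S$ of $h^0(nL)=n^g\deg(A)/g!$ points. The sections of $(2n+1)L$ that vanish on $S$ generate the cotangent space at each of its points. Their zero locus $V$ thus has $\gg\delta(V)^g$ isolated $K$-rational points.

\end{document}
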